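\documentclass[aps,prl,twocolumn]{revtex4-1}
\usepackage{amsmath,amssymb}

\begin{document}

\title{Rejection-free sampling and complete asymptotics of dynamic correlations in the Calogero-Sutherland model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dynamic structure factor of the Calogero-Sutherland model was recently evaluated at rational coupling $\lambda=r/s$ by Metropolis sampling of an $(r+s)$-dimensional integral. We show that it can be sampled exactly at every real $\lambda>0$ and every particle number. A Young diagram is grown box by box, with no rejections and no equilibration, and one run gives a sample for each momentum. In the thermodynamic limit $\omega S(q,\omega)$ becomes the distribution of an explicit random dispersion curve, traced by a Lorentz boost of the quasiparticle velocities. From this representation we derive the complete large-distance expansion of the density correlator, at equal and at imaginary times. This establishes the Haldane-Forrester expansion for every Dyson index $\beta=2\lambda$. For general $\beta$ only its leading term had been proved.
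\end{abstract}
\maketitle

{\it Introduction.}---The frequency response of an interacting quantum fluid is rarely known exactly. The Calogero-Sutherland model (CSM)~\cite{CS} is one of the few exceptions, and its single coupling $\lambda$ covers the whole range from a weakly interacting gas to a quasicrystal. Its dynamic structure factor $S(q,\omega)$ was found at the random-matrix values $\lambda=1/2,1,2$ in Ref.~\cite{SLA}. For rational $\lambda=r/s$ it is an integral over the velocities of $s$ quasiparticles and $r$ quasiholes, conjectured by Haldane and derived in Refs.~\cite{Ha,LPS}. Its edge singularities were obtained in Ref.~\cite{Pustilnik}.

Lleopart, Gangardt, Pustilnik and Astrakharchik~\cite{LGPA} evaluated this integral with the Metropolis algorithm and normalized it by the $f$-sum rule. Their method needs a rational coupling, and its dimension $r+s$ is unbounded on every interval of $\lambda$. The samples are correlated, the divergences of the integrand require reweighting, and each momentum needs its own simulation. In this Letter we remove these restrictions. We keep the idea of normalizing by the $f$-sum rule, and show that this rule expresses conservation of probability in a growth process whose time is the momentum.

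{\it Relation to Luttinger liquids.}---The CSM has Luttinger parameter $K=1/\lambda$. Harmonic-fluid theory~\cite{Haldane81} predicts that its density correlator is a sum of harmonics with wave numbers $2\ell k_F$, decaying with exponents $2\Delta_\ell$, where $\Delta_\ell=\ell^2K$. Forrester obtained the equal-time expansion for integer $\lambda$~\cite{Forrester}. Amplitudes at general $\lambda$ were found by replicas~\cite{GK} and by matching form factors to the effective theory~\cite{Shashi}. Neither approach controls the remainder.

At equal times the correlator is the pair correlation of the Sine$_\beta$ process with $\beta=2\lambda$~\cite{Sine,AN}. Stochastic representations of this static function for all $\beta$ appeared recently~\cite{QV,AN}. Building on Ref.~\cite{QV}, Assiotis proved the leading large-distance term, and stated the complete expansion as an open problem~\cite{Assiotis}. We solve that problem below, including the dependence on imaginary time.

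{\it Calogero-Sutherland model.}---We consider $N$ particles on a ring of length $L$, with density $n=N/L$ and Hamiltonian
\begin{equation}
\hat H=-\frac12\sum_i\partial_i^2+\sum_{i<j}\frac{\lambda(\lambda-1)(\pi/L)^2}{\sin^2(\pi x_{ij}/L)} .
\end{equation}
The ground state is $\prod_{i<j}|\sin(\pi x_{ij}/L)|^\lambda$. We set $\hbar$, the mass and the sound velocity $\lambda\pi n$ to one. Then $k_F=\pi n=K$, and the momentum quantum is $\eta=2\pi/L=2/(\lambda N)$.

The operator $\rho_q=\sum_je^{iqx_j}$ with $q=\eta M>0$ excites states labeled by Young diagrams $\kappa$ with $M$ boxes and at most $N$ rows. Let $\kappa_i$ and $\kappa'_j$ be the row and column lengths. The box in row $i$ and column $j$ has content $\xi=j-1-\lambda(i-1)$ and hook variable $h=\kappa_i-j+\lambda(\kappa_j'-i)$. The excitation energy is
\begin{equation}
E_\kappa=\frac{\eta^2}{2}e(\kappa),\qquad e(\kappa)=\sum_{\square\in\kappa}(\lambda N+2\xi+1-\lambda).
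\end{equation}

{\it Dynamic structure factor.}---At zero temperature
\begin{equation}
S_N(q,\omega)=\frac1N\sum_\kappa|\langle\kappa|\rho_q|0\rangle|^2\delta(\omega-E_\kappa).
\end{equation}
The theory of Jack polynomials gives the form factors for every real $\lambda>0$~\cite{Ha,LPS,Macdonald}:
\begin{gather}
|\langle\kappa|\rho_q|0\rangle|^2=KM^2\,w_0(\kappa)\,W_N(\kappa),\label{ff}\\
w_0=\frac{\lambda\prod'_\square\xi^2}{H(\kappa)},\qquad
W_N=\prod_\square\frac{\lambda N+\xi}{\lambda N+\xi+1-\lambda}.\nonumber
\end{gather}
Here $H(\kappa)=\prod_\square(h+1)(h+\lambda)$, and the prime omits the box $(1,1)$. The share of the state $\kappa$ in the $f$-sum rule $\int\omega S_N\,d\omega=q^2/2$ is
\begin{equation}
\Pi_M(\kappa)=\frac{e(\kappa)\,w_0(\kappa)\,W_N(\kappa)}{\lambda N}.\label{Pi}
\end{equation}
Sampling $E_\kappa$ from $\Pi_M$ therefore samples $2\omega S_N/q^2$.

{\it Results.}---We state three results, each valid for every real $\lambda>0$. They are proved in the End Matter.

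(i) {\it Exact growth rule.} Let $u_0,\dots,u_d$ be the contents of the boxes that can be added to $\kappa$. Let $\bar u_1,\dots,\bar u_d$ be the values of $\xi+1-\lambda$ on the boxes that can be removed. Start from one box, and at each step add the box $u_i$ with probability
\begin{equation}
T_i=\frac{p_i\,u_i^2\,(\lambda N+u_i)}{\lambda\,e(\kappa)},\qquad
p_i=\frac{\prod_j(u_i-\bar u_j)}{\prod_{j\ne i}(u_i-u_j)}.\label{T}
\end{equation}
{\it For every $N$ and $M$, the diagram with $M$ boxes has exactly the distribution $\Pi_M$.}

A run of $M$ steps costs $O(M^{3/2})$ arithmetic operations, whatever the value of $\lambda$. It supplies one frequency for each momentum up to $\eta M$. Different runs are independent. After $\mathcal N$ runs, the cumulative distribution of $2\omega S_N/q^2$ at a given $q$ has uniform error below $\epsilon$ with probability at least $1-2e^{-2\mathcal N\epsilon^2}$~\cite{Massart}. This bound does not depend on $\lambda$, $q$ or $N$, and edge divergences need no treatment.

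(ii) {\it Random dispersion.} At $N=\infty$ the rule becomes $T_i=p_iu_i^2/(\lambda M)$, a limiting member of Kerov's family of growth processes~\cite{Kerov}. As $M\to\infty$, the ratios $\kappa_i/M$ and $\lambda\kappa_j'/M$ in this process converge jointly in distribution to random numbers $a_i$ and $b_j$~\cite{KOO}. Their law depends only on $\lambda$, and $\langle\cdots\rangle_0$ denotes the average over it. Put $\gamma=1-\sum a_i-K\sum b_j\ge0$. For $0<\sigma<1/a_1$ define
\begin{gather}
q(\sigma)=2\sigma\Big[\gamma+\sum_i\frac{a_i}{1-\sigma a_i}+K\sum_j\frac{b_j}{1+\sigma b_j}\Big],\nonumber\\
\omega(\sigma)=\sigma\,\frac{dq}{d\sigma}.\label{curve}
\end{gather}
{\it With probability one, $q(\sigma)$ increases from $0$ to $\infty$, so Eq.~(\ref{curve}) defines a curve $\omega=\Omega(q)$. For every $q>0$ the thermodynamic limit exists and}
\begin{equation}
\omega\,S(q,\omega)=\frac{q^2}{2}\,\big\langle\delta\big(\omega-\Omega(q)\big)\big\rangle_0 .\label{main}
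\end{equation}
The convergence is that of probability distributions in $\omega$, as $N\to\infty$ with $\eta M\to q$.

The quasiparticle and quasihole velocities along the curve are
\begin{equation}
v_i=\frac{1+\sigma a_i}{1-\sigma a_i},\qquad \bar v_j=\frac{1-\sigma b_j}{1+\sigma b_j}.
\end{equation}
A change of $\sigma$ multiplies all ratios $(v-1)/(v+1)$ by the same factor. This is a Lorentz boost with the sound velocity as the invariant speed. At rational $\lambda$ the symmetry can be read off from the integrand of Ref.~\cite{Ha}. We prove it for all $\lambda$. The factor $\omega$ in the $f$-sum rule is the Jacobian $dq/d\ln\sigma$.

As a check, take $\lambda=1$. Only hook diagrams occur, with equal weights, so $a_1=1-b_1$ is uniform on $[0,1]$. Eliminating $\sigma$ gives $\Omega^2=(q-q^2/2)^2+2q^3a_1$. Hence $S=1/(2q)$ for $|q-q^2/2|<\omega<q+q^2/2$, as for free fermions.

(iii) {\it Complete large-distance expansion.} The connected density correlator at imaginary time $\tau\ge0$ is
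\begin{equation}
C(x,\tau)=\frac n\pi\,\mathrm{Re}\int_0^\infty\! dq\int\! d\omega\,S(q,\omega)\,e^{iqx-\omega\tau}.\label{C}
\end{equation}
At $\tau=0$ the transform is taken in the sense of distributions. For $x\neq0$ it equals $n^2[g(x)-1]$, where $g$ is the pair correlation function. Write $\tau-ix=Re^{i\vartheta}$. {\it For every $D>0$, as $R\to\infty$, uniformly in $|\vartheta|\le\pi/2$,}
\begin{equation}
\frac{C}{n^2}=\!\!\sum_{\substack{\ell,k\ge0\\2\Delta_\ell+k<D}}\!\!
\frac{\mathrm{Re}\,[e^{2i\ell k_Fx}f_{\ell k}(\vartheta)]}{(2k_FR)^{2\Delta_\ell+k}}+O(R^{-D}).\label{exp}
\end{equation}
{\it The $f_{\ell k}$ are trigonometric polynomials, with $f_{00}=f_{01}=0$, $f_{02}=2Ke^{-2i\vartheta}$ and, for $\ell\ge1$,}
\begin{equation}
f_{\ell0}=A_\ell=2\,\frac{\prod_{j=1}^{\ell}\Gamma(1+jK)^2}{\prod_{j=1}^{\ell-1}\Gamma(1-jK)^2}.\label{A}
\end{equation}

These amplitudes confirm the replica prediction~\cite{GK}. At $\tau=0$, the dominant term of Eq.~(\ref{exp}) reproduces the asymptotics of Ref.~\cite{Assiotis}. With its first correction, the $\ell$th equal-time harmonic is, for $x>0$,
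\begin{equation}
\frac{A_\ell}{(2k_Fx)^{2\Delta_\ell}}\Big[\cos2\ell k_Fx+2\ell K(\Delta_\ell-1)\frac{\sin2\ell k_Fx}{k_Fx}\Big].\label{first}
\end{equation}
For $\lambda=2$ and $\ell=1$ this is $\frac\pi2\frac{d}{dy}\frac{\sin y}{y}$ with $y=2k_Fx$, in agreement with the symplectic ensemble~\cite{Forrester}.

The same amplitudes govern the soft modes. As $\omega\to0$, the integral of $S$ over frequencies below $\omega$ and momenta near $2\ell k_F$, $\ell\geq1$, is
\begin{equation}
\frac{k_FA_\ell}{\Gamma(1+2\Delta_\ell)}\Big(\frac{\omega}{2k_F}\Big)^{2\Delta_\ell}[1+O(\omega)].\label{soft}
\end{equation}
For $\lambda=r/s$ in lowest terms, $A_\ell$ vanishes exactly when $\ell>r$. For irrational $\lambda$ every umklapp point carries weight.

In summary, the dynamic structure factor of the CSM can be sampled directly at any real coupling. Its thermodynamic limit is an average over dispersion curves, and it obeys the Luttinger-liquid expansion to all orders. The work is analytical, and we report no simulations. We have not obtained a rate of convergence in $N$ for Eq.~(\ref{main}). We have also not treated real-time asymptotics, where the spectral edges contribute further terms.

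\section*{End Matter}

\section{Mathematical Background}

{\it Corner identities.} Induction on the number of boxes gives
\begin{align}
G(z)&\equiv\frac{z\prod_j(z-\bar u_j)}{\prod_i(z-u_i)}\nonumber\\
&=\prod_\square\Big[1+\frac{\lambda}{(z-\xi-1)(z-\xi+\lambda)}\Big].\label{G}
\end{align}
In partial fractions, $G=\sum_ip_iz/(z-u_i)$ and $1/G=1-\sum_j\bar p_j/[z(z-\bar u_j)]$, which defines $\bar p_j$. All $p_i$ and $\bar p_j$ are positive because the $u_i$ and $\bar u_j$ interlace. Expanding to order $z^{-3}$ gives $\sum p=1$, $\sum pu=0$ and
\begin{gather}
\sum pu^2=\sum\bar p=\lambda M,\nonumber\\
\sum pu^3=\sum\bar p\,\bar u=\lambda\sum_\square(2\xi+1-\lambda).\label{mom}
\end{gather}

Let $\kappa^+$ be $\kappa$ with a box of content $u$ added. Let $p$ be the coefficient of that box in $\kappa$, and $\bar p$ its coefficient in $\kappa^+$, where $\bar u=u+1-\lambda$. Kerov's hook identities (Theorem~6.7 and Lemma~7.2 of Ref.~\cite{Kerov}) give $H(\kappa)/H(\kappa^+)=p/\bar p$. For integers $\ell\ge1$ define $w_\ell=\prod_\square(\xi+\ell)^2/H$. Then
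\begin{equation}
w_\ell(\kappa)\,p\,(u+\ell)^2=w_\ell(\kappa^+)\,\bar p .\label{bal}
\end{equation}
This also holds for $\ell=0$ when $\kappa$ is not empty. Summing over all pairs $(\kappa,\kappa^+)$ and using Eq.~(\ref{mom}) gives, by induction on $M$,
\begin{equation}
\sum_{|\kappa|=M}\!w_0=\frac1M,\qquad\sum_{|\kappa|=M}\!w_\ell=\frac{\Gamma(M+\Delta_\ell)}{\Gamma(\Delta_\ell)\,M!}.\label{mass}
\end{equation}
Summing only over $\kappa^+$ shows that the normalized weights are {\it coherent}. This means that removing a box with probability $\bar p/[\lambda(M+1)]$ maps the distribution at size $M+1$ to the one at size $M$.

{\it Shapes.} A shape $X$ consists of nonincreasing sequences $a_i,b_j\ge0$ and a number $\gamma\ge0$, such that
\[
\nu_X=\gamma\delta_0+\sum a_i\delta_{a_i}+K\sum b_j\delta_{-b_j}
\]
has finite mass $|X|$. Shapes converge when $|X|$ and all $a_i,b_j$ converge, which is equivalent to weak convergence of $\nu_X$. The sets $|X|\le Q$ are compact. For smooth $f$ put
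\[
X[f]=\int\frac{f(t)-f(0)}{t}\,d\nu_X(t).
\]
To a diagram we assign the shape $X(\kappa)$ with $a_i=\eta(\kappa_i-i+\frac12)_+$, $b_j=\lambda\eta(\kappa'_j-j+\frac12)_+$ and $|X|=\eta M$.

We use the following theorem~\cite{KOO}: for any coherent family of probability distributions, the law of $X(\kappa)/|X(\kappa)|$ converges weakly as $M\to\infty$. Let $\pi_\ell$ be the limit for $w_\ell$. In particular, $\pi_0$ is the law used in Eq.~(\ref{main}). Write $X=\sigma Y$ with $|Y|=1$. By Eq.~(\ref{mass}), as $\eta\to0$ the measures $\eta^{\Delta_\ell}\sum_\kappa w_\ell(\kappa)\delta_{X(\kappa)}$ converge vaguely to
\begin{equation}
d\mu_0=\frac{d\sigma}{\sigma}\,d\pi_0(Y),\qquad d\mu_\ell=\frac{\sigma^{\Delta_\ell-1}d\sigma}{\Gamma(\Delta_\ell)}\,d\pi_\ell(Y).\label{mu}
\end{equation}
For $\ell=0$ the point $X=0$ is excluded.

Two estimates hold uniformly for bounded $\eta M$:
\begin{align}
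\eta\sum_\square f'(\eta\xi)&=X[f]+O(\eta^{1/2}),\label{box}\\
\frac\eta\lambda\sum_ip_i(u_i+\ell)^2f(\eta u_i)&=\int f\,d\nu_X+o(1).\label{up}
\end{align}
For the first, sum along rows to the right of the diagonal and along columns below it. The diagonal has at most $\sqrt M$ boxes, which bounds the error. For the second, Eqs.~(\ref{G}) and (\ref{box}) give, at large fixed $z$,
\[
\frac\eta\lambda\sum\frac{pu^2}{z-\eta u}=\frac{z[G(z/\eta)-1]}{\lambda\eta}=\int\frac{d\nu_X}{z-t}+o(1).
\]
Both measures are positive, with bounded mass and support, so Eq.~(\ref{up}) follows for $\ell=0$. The terms containing $\ell$ are $O(\eta^{1/2})$, since $\sum p|u|\le\sqrt{\lambda M}$.

\section{Growth Algorithm}

The $T_i$ are nonnegative because $u_i\ge-\lambda N$. Equality holds for a box in row $N+1$, so that row is never started. Equation~(\ref{mom}) gives
\begin{equation}
\sum pu^2(\lambda N+u)=\sum\bar p\,(\lambda N+\bar u)=\lambda e(\kappa),\label{flux}
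\end{equation}
so $\sum T_i=1$. Adding a box multiplies $W_N$ by $(\lambda N+u)/(\lambda N+\bar u)$. With Eq.~(\ref{bal}) this gives
\[
\Pi_M(\kappa)\,T(\kappa\to\kappa^+)=\frac{w_0(\kappa^+)W_N(\kappa^+)}{\lambda^2N}\,\bar p\,(\lambda N+\bar u).
\]
By Eq.~(\ref{flux}) applied to $\kappa^+$, the sum over $\kappa$ equals $\Pi_{M+1}(\kappa^+)$. Since $\Pi_1=1$, result (i) follows.

A diagram has $d\le\sqrt{2M}$ removable boxes. After a step, each surviving $p_i$ is multiplied by the new factor of Eq.~(\ref{G}) at $z=u_i$. At most two new $p_i$ must be computed from Eq.~(\ref{T}). A step therefore costs $O(\sqrt M)$ operations.

\section{Long Columns}

Fix $\ell\ge1$ and write $\Delta=\Delta_\ell$. On the set $b_\ell>0$, put $y_j=1/b_j$ for $j\le\ell$. Let $\tilde X$ be the shape left after deleting $b_1,\dots,b_\ell$. We show that
\begin{equation}
d\mu_0=c_\ell\lambda^\Delta J\prod_{j<k}(y_k-y_j)^{2K}\prod_jy_j^{K-1}dy_j\,d\mu_\ell(\tilde X),\label{col}
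\end{equation}
with the variables restricted to $y_1<\dots<y_\ell<1/\tilde b_1$. Here
\begin{gather*}
c_\ell=K\,\Gamma(K)^\ell\prod_{j=1}^{\ell-1}\Gamma(-jK)^{-2},\\
J=\exp\Big(-2\sum_j\tilde X[\ln(1+y_jt)]\Big)\le1 .
\end{gather*}

Split $\kappa$ into the diagram $\kappa^c$ of its first $\ell$ columns, of lengths $n_j$, and the rest $\tilde\kappa$. Contents in $\tilde\kappa$ are shifted by $\ell$, so $w_0(\kappa)=w_0(\kappa^c)\,w_\ell(\tilde\kappa)\,J_\eta$. The factor $J_\eta$ accounts for the longer hooks in $\kappa^c$. Each column $j$ and each box of $\tilde\kappa$ contribute to it two factors $\zeta/(\zeta+1)$, with $\zeta=\lambda n_j+\xi+O(1)$ and $\zeta>0$. Thus $J_\eta\le1$. By Eq.~(\ref{box}), $J_\eta\to J$ locally uniformly where $\tilde b_1<b_\ell$.

Grouping the rows of $\kappa^c$ by length gives
\begin{multline*}
w_0(\kappa^c)=c_\ell\prod_{j<k}\frac{d_{jk}\,\Gamma(d_{jk}+K)}{\Gamma(d_{jk}+1-K)}\\
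\times\prod_{j}\frac{\Gamma(n_j-K(j-1))^2}{\Gamma(n_j+K(\ell-j+1))\,\Gamma(n_j+1+K(\ell-j))},
\end{multline*}
where $d_{jk}=n_j-n_k+K(k-j)\geq K$. By Stirling's formula this is asymptotic to $c_\ell\prod d_{jk}^{2K}\prod n_j^{K-1-2\ell K}$. For large $n_\ell$ it is also bounded by a constant times that expression. The boundaries $b_j=b_{j+1}$ and $b_\ell=\tilde b_1$ are null for $db\,d\mu_\ell$. Dominated convergence of the Riemann sums in $b_j\simeq\lambda\eta n_j$ now gives Eq.~(\ref{col}).

Since $\mu_\ell$ has no atom at $0$, shapes consisting of finitely many columns and nothing else have $\pi_0$-probability zero. These are the only shapes for which $q(\sigma)$ in Eq.~(\ref{curve}) is bounded. As $dq/d\sigma>0$, the curve $\Omega(q)$ is almost surely defined for all $q>0$.

\section{Boost Symmetry}

Call $F$ a test function if it has compact support in $X\ne0$ and is locally a smooth function of finitely many $X[f]$. Let $V$ be the derivation with $VX[f]=X[t^2f']$. We claim that
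\begin{equation}
\int d\mu_\ell\,\big[VF+(1-\lambda+2\ell)|X|F\big]=0.\label{loop}
\end{equation}
The argument is a discrete loop equation, in the spirit of Ref.~\cite{BGG}.

By a partition of unity, we may take $F$ to be a single smooth function of $|X|$ and finitely many other $X[f]$. Evaluate it on diagrams using the left side of Eq.~(\ref{box}). Multiply Eq.~(\ref{bal}) by $\eta uF(\kappa^+)/\lambda$ and sum over all pairs. On the left, expand $F(\kappa^+)$ about $\kappa$; each argument changes by $\eta f'(\eta u)$. By Eqs.~(\ref{mom}) and (\ref{up}), the coefficient of $w_\ell(\kappa)$ is
\[
\Big(\frac\eta\lambda\sum pu^3+2\ell|X|\Big)F+VF+o(1).
\]
On the right, $u=\bar u-(1-\lambda)$, and the coefficient is
\[
\Big(\frac\eta\lambda\sum\bar p\,\bar u-(1-\lambda)|X|\Big)F.
\]
The two sums cancel exactly by Eq.~(\ref{mom}). Multiplying by $\eta^{\Delta_\ell}$ and letting $\eta\to0$ proves Eq.~(\ref{loop}).

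The flow $\varphi_\epsilon$ of $V$ moves the points $t=a_i,-b_j$ to $t/(1-\epsilon t)$ and leaves $\gamma$ fixed. It maps $\{\epsilon a_1<1\}$ onto $\{\epsilon b_1<1\}$. Take $F$ supported in $\{a_1<2\}$, and for $0\le\epsilon\le\frac12$ put
\[
F_\epsilon=U_\epsilon\cdot(F\circ\varphi_\epsilon^{-1}),\qquad U_\epsilon=e^{(\lambda-1)X[\ln(1+\epsilon t)]}.
\]
We have $(\partial_\epsilon+V)(F\circ\varphi_\epsilon^{-1})=0$ and $(\partial_\epsilon+V)\ln U_\epsilon=(\lambda-1)|X|$. By Eq.~(\ref{loop}) with $\ell=0$, the integral $\int F_\epsilon\,d\mu_0$ does not depend on $\epsilon$.

Define $\mu=U_{1/2}\,\mu_0$ on $\{b_1<2\}$. Since $\mu_0$ is invariant under dilations, we have shown that {\it $\mu$ is the image of $\mu_0$, restricted to $a_1<1$, under the map $\Phi(Z)=\varphi_{1/2}(2Z)$.}

\section{Thermodynamic Limit}

By Eq.~(\ref{box}), the limiting momentum and energy of a shape are $P=X[t]$ and $E=X[t+t^2/2]$. The same equation gives $W_N\to U_{1/2}$ locally uniformly on $\{b_1<2\}$. For $X=\Phi(\sigma Y)$,
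\begin{equation}
P=\int\frac{2\sigma\,d\nu_Y}{1-\sigma t},\qquad E=\int\frac{2\sigma\,d\nu_Y}{(1-\sigma t)^2}=\sigma\frac{dP}{d\sigma},\label{PE}
\end{equation}
which is Eq.~(\ref{curve}). Hence
\begin{equation}
E\,d\mu=dP\,d\pi_0(Y).\label{jac}
\end{equation}

Equation~(\ref{Pi}) can be written as $\Pi_M=(E_\kappa/q)W_N\cdot Mw_0$. On $\{b_1<2\}$ it therefore converges vaguely to the measure $\Pi^q$ obtained by multiplying the law of $qY$ by $EU_{1/2}/q$. By definition $E\,d\mu=dq\,d\Pi^q$. Comparison with Eq.~(\ref{jac}) shows that, for almost every $q$, $\Pi^q$ is the law of $\Phi(\sigma(q)Y)$. Both families are vaguely continuous in $q$, so they agree for every $q$. In particular $\Pi^q$ has mass one. No probability escapes to $b_1=2$, and the convergence is weak. This proves result (ii).

We must also exclude elastic peaks of $S$ at $\omega=0$, which $\omega S$ does not detect. The measure $\eta\sum_qS_N\,d\omega$ gives each diagram the weight $P^2w_0W_N/2$. The function $E$ vanishes only at $X=0$ and at the shapes made of $\ell$ columns with $b_j=2$. A $\delta$-neighborhood of $X=0$ has weight $O(\delta^2)$ by Eq.~(\ref{mass}). Near the other shapes, the $j$th long column contributes to $W_N$ the factor
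\[
\prod_{i=1}^{n_j}\frac{N-i+1+K(j-1)}{N-i+Kj}=O\Big(\Big[\frac{N+1-n_j}{N}\Big]^{K-1}\Big),
\]
and the remaining boxes give a bounded factor. With the bound on $w_0$ found above, a $\delta$-neighborhood has weight $O(\delta^{\ell K+\Delta_\ell})$ as $N\to\infty$. There are thus no elastic peaks, and $S\,dq\,d\omega$ is the image of $P^2d\mu/2$. Equation~(\ref{C}) becomes
\begin{equation}
\frac{C(x,\tau)}{n^2}=\frac\lambda2\,\mathrm{Re}\int d\mu\,P^2e^{iPx-E\tau}.\label{Cmu}
\end{equation}

\section{Large-Distance Expansion}

Below, $c$ denotes positive constants that depend only on $\lambda$ and on the order of the expansion.

{\it Sectors.} Write $X=\Phi(Z)$, with $Z$ distributed by $\mu_0$. Sector $\ell$ is the set where exactly $\ell$ columns of $Z$ have $b_j>1$, so that $\ell$ quasiholes have negative velocity. In the variables of Eq.~(\ref{col}), $P=2\ell k_F+P_+-P_-$ and $E=E_++E_-$, with
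\begin{align*}
P_+&=\int\frac{2\,d\nu_{\tilde Z}}{1-t},&E_+&=\int\frac{2\,d\nu_{\tilde Z}}{(1-t)^2},\\
P_-&=\sum_j\frac{2Ky_j}{1+y_j},&E_-&=\sum_j\frac{2Ky_j}{(1+y_j)^2}.
\end{align*}
Put $r_+=|\tilde Z|$ and $r_-=K\sum y_j$. Since $y_j<1$ and $-1\le t<1$,
\begin{equation}
r_++r_-\le2E,\qquad|P-2\ell k_F|\le2E.\label{ineq}
\end{equation}
The Laguerre-Selberg integral~\cite{Forrester} over $0<y_1<\dots<y_\ell$ is
\[
\int\prod_{j<k}(y_k-y_j)^{2K}\prod_jy_j^{K-1}e^{-y_j}dy_j=\prod_{j=1}^\ell\frac{\Gamma(jK)^2}{\Gamma(K)}.
\]
It turns Eq.~(\ref{col}) into
\begin{equation}
d\mu=\frac{\lambda^{2\Delta}A_\ell}{2\ell^2K}\,J\,\frac{(r_+r_-)^{\Delta-1}}{\Gamma(\Delta)^2}\,dr_+dr_-\,d\varpi,\label{sector}
\end{equation}
where $\varpi$ is a probability measure on the directions $\tilde Z/r_+$ and $y/r_-$. In sector $0$ we have $r_-=0$, $J=1$ and $d\mu=(dr_+/r_+)\,d\pi_0$.

Near $r_\pm=0$ all these functions are analytic, uniformly in the directions. They satisfy $P_\pm,E_\pm=2r_\pm+O(r_\pm^2)$ and $J=1+O(r_+r_-)$. Integrating $P^2d\mu/2$ over $E<\omega$ gives Eq.~(\ref{soft}).

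{\it Bounds on all sectors.} The reflection formula gives $|1/\Gamma(1-jK)|\le\Gamma(jK)$, and so $\ln A_\ell\le2\Delta_\ell\ln\ell+O(\ell^2)$. Also $\ln\Gamma(1+2\Delta_\ell)=4\Delta_\ell\ln\ell+O(\ell^2)$. Using $J\le1$ and Eq.~(\ref{ineq}), we obtain for all $\Lambda>0$ and $\ell\ge1$
\begin{align}
\mu(\text{sector }\ell,\ E\le\Lambda)&\le\frac{A_\ell\,(2\lambda\Lambda)^{2\Delta_\ell}}{2\ell^2K\,\Gamma(1+2\Delta_\ell)}\nonumber\\
&\le(c\Lambda/\ell)^{2\Delta_\ell}.\label{tail}
\end{align}
For $\delta\le1\le\Lambda$ it follows that
\begin{equation}
\int_{\delta/2\le E\le\Lambda}P^2d\mu=O(\Lambda^3/\delta).\label{poly}
\end{equation}
Indeed, the sectors $\ell>2c\Lambda$ contribute $O(1)$ by Eq.~(\ref{tail}). In the others $P=O(\Lambda)$, and Eq.~(\ref{jac}) gives $\int_{P\le Q}EP^2d\mu=Q^3/3$.

{\it High energies.} Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,\frac12]$ and to $0$ beyond $1$. Set $\delta=R^{-3/4}$, and split the integral in Eq.~(\ref{Cmu}) with $\chi(E/\delta)$. By Eq.~(\ref{jac}), the part containing $1-\chi$ is
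\[
I=\int_0^\infty\!dq\,e^{iqx}\langle B\rangle_0,\qquad B=\frac{q^2}{\Omega}\,[1-\chi(\Omega/\delta)]\,e^{-\Omega\tau}.
\]
If $\tau\ge R/2$, then $e^{-E\tau}\le e^{-R\delta/8}e^{-E}$ on its support for large $R$. By Eq.~(\ref{poly}), $I$ is then smaller than any power of $1/R$.

Otherwise $|x|\ge R/2$, and we integrate by parts in $q$. Put $v=(1+\sigma t)/(1-\sigma t)$. The operator $\sigma\partial_\sigma$ multiplies the positive integrand of $E$ in Eq.~(\ref{PE}) by $v$, and $\sigma\partial_\sigma v=(v^2-1)/2$. On the support of $\nu_Y$ we have $v^2\le1+2E$. Hence $|(\sigma\partial_\sigma)^kE|\le cE(1+E)^{k/2}$. Since $\partial_q=E^{-1}\sigma\partial_\sigma$,
\[
|\partial_q^k\Omega|\le c\,\Omega\,\Theta^k,\qquad\Theta=\sqrt{1+\Omega}/\Omega .
\]
The inequality $\Omega\le q+q^2/2$ shows that $1/q\le c\Theta$, and that $B$ vanishes near $q=0$. Therefore, uniformly in $\tau\ge0$,
\[
|\partial_q^kB|\le c\,q^2\,\Omega^{-1}\Theta^k\,\mathbf 1_{\Omega\ge\delta/2}.
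\]
For $k\ge7$, apply Eq.~(\ref{poly}) to $E\le1$ and to dyadic ranges of $E\geq1$. This gives $\int dq\,\langle|\partial_q^kB|\rangle_0\le c\,\delta^{-k-1}$. So $I$ is a continuous function of $x\ne0$, even at $\tau=0$, and
\[
|I|\le c\,R^{-k}\delta^{-k-1}=c\,R^{(3-k)/4}.
\]
As $k$ is arbitrary, this part is again negligible to all orders.

{\it Low energies.} By Eq.~(\ref{tail}), the sectors $\ell\ge\ell_0$ contribute $O(\delta^{2\Delta_{\ell_0}})$ to the part containing $\chi$. This is $O(R^{-D})$ for large $\ell_0$. In each of the remaining sectors, put $z=\tau-ix$ and write
\[
P^2J\,e^{iPx-E\tau}=e^{2i\ell k_Fx}\,e^{-2zr_+-2\bar zr_-}\,\Psi .
\]
The function $\Psi$ is analytic and uniformly bounded for complex $|r_\pm|\le R^{-1/2}$, while the cutoff restricts us to $r_\pm\le2R^{-3/4}$. By Cauchy's estimate, its Taylor polynomial of degree $k$ approximates it within $O(R^{-(k+1)/4})$. For $\ell=0$ we keep a factor $r_+^2$ outside this expansion, so that the error is integrable. The Taylor monomials are $x^i\tau^jr_+^ar_-^b$ with $a+b\ge2(i+j)$.

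In the integral of each monomial the cutoff can be removed, with an error smaller than any power of $1/R$. Indeed, where $\chi\ne1$ one of $r_\pm$ exceeds $c\delta$. After a partition of unity, each integration by parts in that variable gains a factor $1/(R\delta)=R^{-1/4}$. The case $\tau=0$ is reached as the limit $\tau\to0^+$. What remains are Gamma integrals, such as
\[
\int_0^\infty r_+^{\Delta+a-1}e^{-2zr_+}dr_+=\Gamma(\Delta+a)\,(2z)^{-\Delta-a}.
\]
After averaging over directions, each monomial thus gives $R^{-2\Delta-k}$ times a trigonometric polynomial in $\vartheta$, where now $k=a+b-i-j$. Since $k\ge(a+b)/2$, each order receives finitely many terms. This proves Eq.~(\ref{exp}).

{\it Coefficients.} For $\ell=0$ the leading term is $\frac\lambda2\int4r_+e^{-2zr_+}dr_+=\lambda/(2z^2)$, which gives $f_{02}$. For $\ell\ge1$ we have $\Psi(0)=(2\ell K)^2$, and Eqs.~(\ref{Cmu}) and (\ref{sector}) give $f_{\ell0}=A_\ell$. This completes the proof of result (iii).

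For the next order, Eq.~(\ref{loop}) with $F=F(|X|)$ shows that the directional average of $\tilde Z[t^2]$ is $(2\ell+1-\lambda)r_+^2/(\Delta+1)$. Integration by parts with $\sum_j\partial_{y_j}y_j^2$ in the Laguerre-Selberg integral shows that the average of $K\sum y_j^2$ is $(2\ell-1+\lambda)r_-^2/(\Delta+1)$. At $\tau=0$ the terms with $k=1$ in $\Psi/\Psi(0)$ are
\[
\frac{2(r_+-r_-)}{\ell K}+2ix\Big(\tilde Z[t^2]+K\sum_jy_j^2\Big).
\]
The Gamma integrals replace $r_\pm$ by $\pm i\Delta/(2x)$ and $r_\pm^2$ by $-\Delta(\Delta+1)/(4x^2)$. The total is $2i\ell(1-\Delta)/x$, which gives Eq.~(\ref{first}).

\end{document}
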